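\documentclass[reqno,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{introcor}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\rH}{\widetilde{H}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\FSym}{FSym}
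\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Simple groups with prescribed finiteness properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E32; Secondary 20F65, 20J05, 20B22, 57M07}
\keywords{Simple group, finiteness properties, quasi-retract, highly transitive action, ascending HNN extension, twisted Brin--Thompson group}

\begin{abstract}
We show that every finitely generated group $H$ embeds as a quasi-retract in a simple group that has the same homological finiteness properties as $H$, over every commutative ring. The homotopical finiteness properties can be matched as well, except when $H$ is finitely presented with unsolvable word problem, in which case this is impossible. We also show that every countable group embeds in a simple group of type $\FP_\infty$, and that such simple groups fall into continuum many quasi-isometry classes. These results answer two questions of Llosa Isenrich, Schesler and Wu.
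\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

A group $G$ is of type $\F_n$ if some $K(G,1)$ has finitely many cells in dimensions up to $n$. It is of type $\FP_n(R)$, for a commutative ring $R$, if the trivial $RG$-module $R$ has a projective resolution that is finitely generated in degrees up to $n$. Skipper, Witzel and Zaremsky \cite{SWZ19} constructed, for each $n$, a simple group of type $\F_{n-1}$ but not $\F_n$. Their groups inherit these properties from carefully chosen metabelian quasi-retracts. We prove that the quasi-retract can be arbitrary:

\begin{mainthm}
Every finitely generated group $H$ is a subgroup and a quasi-retract of a finitely generated simple group $\Gamma$ such that, for all $n$ and $R$, the group $\Gamma$ is of type $\FP_n(R)$ if and only if $H$ is. Unless $H$ is finitely presented with unsolvable word problem, $\Gamma$ can be chosen so that in addition, for all $n$, it is of type $\F_n$ if and only if $H$ is.
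\end{mainthm}

The exception cannot be removed, since finitely generated subgroups of finitely presented simple groups have solvable word problem \cite{Kuz58}. In the homological statement one can also require $\Gamma$ to contain any given countable group; see Theorem~\ref{thm:precise}. We say that two groups are \emph{separated} by finiteness properties if one of the properties $\F_n$ or $\FP_n(R)$ holds for exactly one of them. Finitely generated groups that are separated are not quasi-isometric. Writing $\FP_n$ for $\FP_n(\Z)$, we obtain:

\begin{introcor}\leavevmode
\begin{enumerate}
\item Every countable group embeds in a simple group of type $\FP_\infty$.
\item For every $n\ge 2$ there are continuum many simple groups of type $\FP_{n-1}$ but not $\FP_n$ that are pairwise separated by finiteness properties.
\item There are continuum many quasi-isometry classes of simple groups of type $\FP_\infty$.
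\end{enumerate}
\end{introcor}

After \cite{SWZ19}, a second family of simple groups of type $\F_{n-1}$ but not $\F_n$ was found by Belk and Zaremsky \cite{BZ22} among their twisted Brin--Thompson groups. They also embedded every finitely generated group as a quasi-retract in a finitely generated simple group, without control of higher finiteness properties. The closest predecessor of the Main Theorem is due to Llosa Isenrich, Schesler and Wu \cite[Theorem~1.4]{LSW25}, who proved it for finitely generated subgroups of $\GL_d(\mathbb{Q})$. Applying this to the groups of Bestvina and Brady \cite{BB97}, they obtained a simple group of type $\FP_\infty$ that is not finitely presented. They asked whether $\mathbb{Q}$ can be replaced by $\mathbb{C}$, and whether every countable group embeds in a simple group of type $\FP_2$ \cite[Questions~1.10 and~1.12]{LSW25}. We answer both questions positively. The constructions of \cite{SWZ19,LSW25} start from only countably many groups, whereas parts (2) and (3) of the Corollary reach the largest possible cardinality.

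There has been rapid progress on embedding theorems. Leary \cite{Lea18} embedded every countable group in a group of type $\FP_2$. Bartholdi and Mikhailov \cite{BM26} raised this to $\FP_n$ and, using an argument of OpenAI, to $\FP_\infty$; their overgroups are not simple. OpenAI \cite{OAI26} proved that every finitely generated group with solvable word problem embeds in a simple group of type $\F_\infty$, a strong form of the Boone--Higman conjecture. Part (1) of the Corollary is the homological counterpart of that theorem, with no algorithmic hypothesis.

Our proof owes a great deal to \cite{OAI26}. From there we take a homological criterion for ascending HNN extensions, a computation with idempotents over $\FF_2$ and $\FF_3$, and the plan of applying the twisted Brin--Thompson construction to a highly transitive group whose stabilizers are all ascending HNN extensions. In \cite{OAI26} the base of the HNN extension is built from an algorithm for the word problem. Our first new ingredient replaces that construction: the required endomorphisms already exist on the full symmetric group of a countable set, where they are all conjugate, and so they can be captured inside a finitely generated subgroup. The second is a diagonal extension of a wreath product, which imposes the finiteness properties of $H$ on all stabilizers at once. We include proofs of the homological tools that we borrow. The embedding theorem of \cite{OAI26} is used only for the last sentence of the Main Theorem, and only when $H$ is finitely presented.

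Sections~\ref{sec:fin} and~\ref{sec:tbt} contain background on finiteness properties and on twisted Brin--Thompson groups. Section~\ref{sec:null} gives a criterion for type $\FP_\infty$, and Section~\ref{sec:universal} produces endomorphisms to which it applies. These are combined in Section~\ref{sec:ht} to embed every countable group in a highly transitive group with stabilizers of type $\FP_\infty$. Section~\ref{sec:transfer}, which is independent of the preceding three sections, shows how to prescribe the finiteness properties of the stabilizers. The Main Theorem and the Corollary are deduced in Section~\ref{sec:proof}.

\section{Finiteness properties and quasi-isometries}\label{sec:fin}

Rings are commutative with $1\neq 0$, and homology has integer coefficients unless stated otherwise. We allow $n=\infty$ in $\F_n$ and $\FP_n(R)$. We use the following facts freely. Type $\F_n$ implies $\FP_n$, which implies $\FP_n(R)$. Both $\F_1$ and $\FP_1(R)$ mean finite generation. A finitely presented group of type $\FP_n$ is of type $\F_n$. Each of these properties is preserved by commensurability and by group extensions.

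\begin{definition}[Scale, Rips complex]
A \emph{scale} in a group $G$ is a finite symmetric subset $D$ containing $1$. The \emph{Rips complex} $\Delta_D(G)$ is the simplicial set whose $k$-simplices are the tuples $(g_0,\dots,g_k)$ with $g_i^{-1}g_j\in D$ for all $i,j$. Its base point is the vertex $1$.
\end{definition}

The group $G$ acts freely on $\Delta_D(G)$, with finitely many orbits in each dimension, and the union $\Delta(G)$ of all the $\Delta_D(G)$ is contractible. A homomorphism $\alpha\colon G\to G'$ induces a pointed map $\Delta_D(G)\to\Delta_{D'}(G')$ whenever $\alpha(D)\subseteq D'$. Moreover $\Delta_{D\times D}(G\times G)=\Delta_D(G)\times\Delta_D(G)$.

By Brown's criterion \cite[Theorem~2.2]{Bro87}, $G$ is of type $\FP_n(R)$ if and only if for each $k<n$ and each scale $D$ there is a scale $D'\supseteq D$ for which $\rH_k(\Delta_D(G);R)\to\rH_k(\Delta_{D'}(G);R)$ is zero. We also need the criterion of Bieri and Eckmann:

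\begin{theorem}[\cite{BE74}]\label{thm:BE}
A finitely generated group $G$ is of type $\FP_\infty$ if and only if $H_k(G;\prod_I\Z G)=0$ for all $k\ge1$ and all sets $I$.
\end{theorem}

\begin{definition}[Quasi-retract]
Let $G$ and $Q$ be finitely generated groups with word metrics. We call $Q$ a \emph{quasi-retract} of $G$, and $\rho$ a \emph{quasi-retraction}, if there are Lipschitz maps $\iota\colon Q\to G$ and $\rho\colon G\to Q$ such that $\rho\iota$ is at bounded distance from the identity.
\end{definition}

\begin{theorem}[{\cite[Theorem~8]{Alo94}}]\label{thm:alonso}
Each of the properties $\F_n$ and $\FP_n(R)$ passes from a finitely generated group to its quasi-retracts.
\end{theorem}

The coefficient ring plays no role in the proof. Indeed, $\iota$ and $\rho$ induce maps of Rips complexes whose composite is homotopic to an inclusion after enlarging the scale, so Brown's criterion applies.

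\section{Oligomorphic actions and twisted Brin--Thompson groups}\label{sec:tbt}

Let $G$ act on a countably infinite set $S$. For $T\subseteq S$ we write $G_T$ for the pointwise stabilizer of $T$. The action is \emph{oligomorphic} if $G$ has finitely many orbits on $S^k$ for every $k$. It is \emph{highly transitive} if $G$ is transitive on $k$-tuples of distinct points for every $k$.

\begin{definition}[Type of an action]
Let $\calP$ be one of the properties $\F_n$ or $\FP_n(R)$. An action of $G$ on a countably infinite set $S$ is \emph{of type $\calP$} if it is faithful and oligomorphic and $G_T$ is of type $\calP$ for every finite $T\subseteq S$, including $T=\emptyset$.
\end{definition}

\begin{example}\label{ex:F}
Thompson's group $F$ is of type $\F_\infty$ \cite{BG84}. It acts faithfully on the set $Y$ of dyadic rationals in $(0,1)$, and transitively on $k$-element subsets for each $k$. The stabilizer of $k$ points is the product of $k+1$ copies of $F$, each acting on a complementary interval as $F$ acts on $(0,1)$. So this action is of type $\F_\infty$.
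\end{example}

To a faithful action of $G$ on $S$, Belk and Zaremsky associate the \emph{twisted Brin--Thompson group} $SV_G$. It consists of the homeomorphisms of $(\{0,1\}^\N)^S$ that are given piecewise by prefix replacements and by permutations of the coordinates coming from $G$. We need only the following properties.

\begin{theorem}[{\cite[Theorems~A, B, D and~3.4]{BZ22}}]\label{thm:BZ}
Let a finitely generated group $G$ act faithfully on a countable set $S$ with finitely many orbits. Then $SV_G$ is finitely generated and simple, it contains $G$, and there is a quasi-retraction $SV_G\to G$ that is the identity on $G$. If the action is of type $\F_n$ then $SV_G$ is of type $\F_n$.
\end{theorem}

The proof of the last statement also gives its homological version.

\begin{proposition}\label{prop:BZhom}
If the action of $G$ on $S$ is of type $\FP_n(R)$ then $SV_G$ is of type $\FP_n(R)$.
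\end{proposition}

\begin{proof}
We may assume $n<\infty$. In \cite[Sections~5--7]{BZ22} it is shown that, for any faithful oligomorphic action, $SV_G$ acts on a contractible simplicial complex $\calX$ that is filtered by invariant subcomplexes $\calX_m$ and has the following properties.
\begin{itemize}
\item Each $\calX_m$ is cocompact \cite[Proposition~6.7]{BZ22}.
\item Each simplex stabilizer is commensurable with a finite direct product of groups $G_T$, with $T$ finite and possibly empty \cite[Proposition~6.5]{BZ22}.
\item The connectivity of $\calX_m$ tends to infinity with $m$, by Morse theory and the bound on descending links in \cite[Proposition~7.9]{BZ22}.
\end{itemize}
Thus $SV_G$ acts cocompactly on an $(n-1)$-connected complex with stabilizers of type $\FP_n(R)$, and \cite[Proposition~1.1]{Bro87} applies.
\end{proof}

The main theorem of \cite{OAI26} is obtained by applying Theorem~\ref{thm:BZ} to the action provided by the next result.

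\begin{theorem}[{\cite[Section~4; see also Sections~1.1 and~1.2]{OAI26}}]\label{thm:OAI}
Every finitely generated group with solvable word problem embeds in a group that has a highly transitive action of type $\F_\infty$.
\end{theorem}

\section{Proving type $\FP_\infty$}\label{sec:null}

The criterion in this section is a variant of \cite[Section~2]{OAI26}, where the endomorphism is assumed to factor through a finitely presented group and the conclusion is type $\F_\infty$. A version without that assumption appears in \cite[Appendix~A]{BM26}. The underlying K\"unneth argument goes back to Baumslag, Dyer and Heller \cite{BDH80}.

For endomorphisms $\alpha,\beta,\gamma$ of a group $U$ we write $\gamma=\alpha*\beta$ if $\alpha(U)$ and $\beta(U)$ commute elementwise and $\gamma(u)=\alpha(u)\beta(u)$ for all $u\in U$.

\begin{definition}[Additive, null]
Let $\calE$ be a set of endomorphisms of $U$. A function $z$ from $\calE$ to an abelian group is \emph{additive} if $z(\gamma)=z(\alpha)+z(\beta)$ whenever $\alpha,\beta,\gamma\in\calE$ and $\gamma=\alpha*\beta$. We call $\varphi\in\calE$ \emph{null in $\calE$} if $z(\varphi)=0$ for every additive function $z$ on $\calE$.
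\end{definition}

\begin{observation}\label{obs:finite}
If $\varphi$ is null in $\calE$ then it is null in a finite subset of $\calE$.
\end{observation}

\begin{proof}
Being null means that, in the free abelian group on $\calE$, the element $\varphi$ is an integral combination of elements $\gamma-\alpha-\beta$ with $\gamma=\alpha*\beta$. Such a combination is finite.
\end{proof}

\begin{lemma}[Uniform fillings]\label{lem:fill}
Let $U$ be finitely generated and let $\varphi$ be null in a set $\calE$ of endomorphisms of $U$. For every $k\ge0$ and every scale $D$ there are $m\ge0$ and a scale $D'\supseteq\varphi^m(D)$ such that
\[
\varphi^m_*\colon\rH_k(\Delta_D(U))\to\rH_k(\Delta_{D'}(U))
\]
is zero.
\end{lemma}

\begin{proof}
We assume that $\calE$ is finite, write $\Delta_D$ for $\Delta_D(U)$, and induct on $k$. For $k=0$ take $m=0$ and let $D'\supseteq D$ generate $U$, so that $\Delta_{D'}$ is connected.

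Let $k\ge1$. A map that is zero on homology stays zero after composing with further powers of $\varphi$ and enlarging the scale. So by induction there are powers $\theta_1,\theta_2$ of $\varphi$ and scales $D_1,D_2$ such that both of the maps
\[
\Delta_D\xrightarrow{\theta_1}\Delta_{D_1}\xrightarrow{\theta_2}\Delta_{D_2}
\]
are zero on $\rH_j$ for all $j<k$. Put $\theta=\theta_2\theta_1$.

For a pointed simplicial set $L$, let $K(L)\le H_k(L\times L)$ be the intersection of the kernels of the two projections to $H_k(L)$. It is naturally isomorphic to $\rH_k(L\wedge L)$, so the K\"unneth formula gives a natural exact sequence
\[
0\to\bigoplus_{i+j=k}\rH_i(L)\otimes\rH_j(L)\to K(L)\to\bigoplus_{i+j=k-1}\Tor(\rH_i(L),\rH_j(L))\to0.
\]
Every summand in the outer terms involves a degree less than $k$. Hence $\theta_1\times\theta_1$ maps $K(\Delta_D)$ into the left-hand term for $\Delta_{D_1}$, and $\theta_2\times\theta_2$ kills that term. Thus $\theta\times\theta$ kills $K(\Delta_D)$.

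Let $d,i_1,i_2\colon U\to U\times U$ be the diagonal and the two factor inclusions. For $x\in H_k(\Delta_D)$ the class $d_*x-i_{1*}x-i_{2*}x$ lies in $K(\Delta_D)$. Therefore $y=\theta_*x$ satisfies
\begin{equation}\label{eq:primitive}
d_*y=i_{1*}y+i_{2*}y\quad\text{in }H_k(\Delta_{D_2}\times\Delta_{D_2}).
\end{equation}
Choose a scale $D'$ containing $\alpha(D_2)\beta(D_2)$ for all $\alpha,\beta\in\calE$. If $\gamma=\alpha*\beta$ in $\calE$, then the homomorphism $(u,v)\mapsto\alpha(u)\beta(v)$ induces a map $\Delta_{D_2}\times\Delta_{D_2}\to\Delta_{D'}$. Applying it to \eqref{eq:primitive} gives $\gamma_*y=\alpha_*y+\beta_*y$. So $\alpha\mapsto\alpha_*y$ is an additive function $\calE\to H_k(\Delta_{D'})$, and hence $(\varphi\theta)_*x=\varphi_*y=0$. Neither the power $\varphi\theta$ nor the scale $D'$ depends on $x$, which completes the induction.
\end{proof}

\begin{theorem}\label{thm:null}
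Let $U$ be finitely generated and let $\varphi$ be an injective endomorphism of $U$ that is null in some set of endomorphisms of $U$. Then the ascending HNN extension
\[
E=\langle U,t\mid tut^{-1}=\varphi(u)\text{ for }u\in U\rangle
\]
is of type $\FP_\infty$.
\end{theorem}

\begin{proof}
The augmented chain complex of the Bass--Serre tree is the exact sequence
\begin{equation}\label{eq:tree}
0\to\Z[E/U]\xrightarrow{1-\tau}\Z[E/U]\to\Z\to0,\qquad\tau(eU)=et^{-1}U.
\end{equation}
The map $\tau$ lifts to the free resolution $\Z E\otimes_U C_*(\Delta(U))$ of $\Z[E/U]$ by the formula $e\otimes c\mapsto et^{-1}\otimes\varphi_*c$. For the right module $M=\prod_I\Z E$ we obtain exact sequences
\[
H_k(U;M)\xrightarrow{1-\tau}H_k(U;M)\to H_k(E;M)\to H_{k-1}(U;M)\xrightarrow{1-\tau}H_{k-1}(U;M).
\]
Each $C_k(\Delta_D(U))$ is a finitely generated free $\Z U$-module, so tensoring with it commutes with direct products. Since $\Z E$ is free over $\Z U$, it follows that
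\[
H_k(U;M)=\varinjlim_D H_k\bigl(M\otimes_U C_*(\Delta_D(U))\bigr)=\varinjlim_D\ \prod_I\Z E\otimes_U H_k(\Delta_D(U)).
\]
Here $\tau^m$ acts in each coordinate by $e\otimes x\mapsto et^{-m}\otimes\varphi^m_*x$. For $k\ge1$, Lemma~\ref{lem:fill} shows that every element of $H_k(U;M)$ is killed by a power of $\tau$, so $1-\tau$ is bijective. For $k=0$ we have $H_0(U;M)=\prod_I\Z[E/U]$, because $\Delta_D(U)$ is connected for large $D$, and there $1-\tau$ is injective by \eqref{eq:tree}. Hence $H_k(E;M)=0$ for all $k\ge1$. As $E$ is finitely generated, Theorem~\ref{thm:BE} applies.
\end{proof}

\section{Universal endomorphisms}\label{sec:universal}

Let $X$ be a countably infinite set and let $W=\Sym(X)$ be the group of all its permutations. A subgroup of $W$ is \emph{open} if it contains $W_T$ for some finite $T$. Each $W_T$ has countable index and finitely many double cosets in $W$. So there are only countably many open subgroups, and each has countable index.

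By a \emph{$W$-set} we always mean a countable set with an action of $W$ whose point stabilizers are open. Let $\Omega$ be the $W$-set consisting of countably infinitely many copies of $W/K$ for each open subgroup $K$. In particular $\Omega$ contains fixed points and a copy of $X$.

\begin{definition}[Universal]
A $W$-set is \emph{universal} if it contains a copy of $\Omega$. An endomorphism $\alpha$ of $W$ is \emph{universal} if $X_\alpha$, the set $X$ with $W$ acting through $\alpha$, is a universal $W$-set.
\end{definition}

\begin{observation}\label{obs:unique}
Every universal $W$-set is isomorphic to $\Omega$. Universal endomorphisms exist and are injective. If $\alpha$ and $\beta$ are universal then there is $w\in W$ with $\beta(g)=w\alpha(g)w^{-1}$ for all $g\in W$.
\end{observation}

\begin{proof}
In a universal $W$-set each isomorphism type of orbit occurs exactly $\aleph_0$ times, which proves the first claim. Any bijection $X\to\Omega$ defines a universal endomorphism, and the action on $\Omega$ is faithful. For the last claim let $w$ be an isomorphism $X_\alpha\to X_\beta$.
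\end{proof}

For example, the product of $\Omega$ with any $W$-set that has a fixed point is isomorphic to $\Omega$. So is the permutation module $\FF_p[\Omega]$, for every prime $p$. Thus one and the same action can be regarded as linear over $\FF_2$ and as linear over $\FF_3$.

\begin{lemma}\label{lem:closure}
Let $\varphi$ be a universal endomorphism of $W$.
\begin{enumerate}
\item The endomorphism $\varphi^2$ is universal.
\item If $T\subseteq X$ is finite and $\varphi(W_T)\le W_T$, then $\varphi$ restricts to a universal endomorphism of $W_T=\Sym(X\setminus T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For finite $T$, the subgroup $\varphi^{-1}(W_T)$ is a finite intersection of point stabilizers of $X_\varphi$, so it is open. Hence preimages under $\varphi$ of open subgroups are open, and $X_{\varphi^2}$ is a $W$-set. An equivariant injection $X\to X_\varphi$ is also an equivariant injection $X_\varphi\to X_{\varphi^2}$, so $X_{\varphi^2}$ contains a copy of $\Omega$.

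(2) The open subgroups of $\Sym(X\setminus T)$ are exactly the open subgroups $K$ of $W$ that lie in $W_T$, and for such $K$ the set $W/K$ contains $W_T/K$. So $X_\varphi$ is universal as a $W_T$-set. It remains universal after deleting the finitely many fixed points that make up $T$.
\end{proof}

The next lemma and its proof are taken from the idempotent computation in \cite[Section~2.1]{OAI26}. We write $e_{ij}$ for the matrix units.

\begin{lemma}\label{lem:idem}
Let $p$ be a prime and let $z$ be a function from the non-zero idempotents of $M_3(\FF_p)$ to an abelian group, such that $z(e+e')=z(e)+z(e')$ whenever $ee'=e'e=0$. Then $p\,z(e_{11})=p\,z(e_{22})$.
\end{lemma}

\begin{proof}
The idempotents of rank one are the products $v\lambda$ of a column $v$ and a row $\lambda$ with $\lambda v=1$. Fix a column $v\ne0$ and a row $\mu\neq0$ with $\mu v=0$. For $\lambda$ with $\lambda v=1$ put $q(\lambda)=z(v(\lambda+\mu))-z(v\lambda)$.

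Let $\nu$ be a row with $\nu v=0$ that is not a multiple of $\mu$. Then $\lambda,\mu,\nu$ are independent, so there is a column $w$ with $\lambda w=\nu w=0$ and $\mu w=1$. For $\lambda'\in\{\lambda,\lambda+\nu\}$, both sides of
\[
v\lambda'+w\mu=v(\lambda'+\mu)+(w-v)\mu
\]
are sums of two orthogonal idempotents. Hence $q(\lambda')=z(w\mu)-z((w-v)\mu)$, and so $q(\lambda+\nu)=q(\lambda)$. This holds for all $\lambda$, and also with $\mu+\nu$ in place of $\nu$. Therefore $q(\lambda+\mu)=q(\lambda+\mu+\nu)=q(\lambda)$, and $p\,q(\lambda)$ equals the telescoping sum $\sum_{j=0}^{p-1}q(\lambda+j\mu)=0$.

We have shown that $p\,z(v\lambda)$ is unchanged when $\lambda$ varies and $v$ is fixed. By transposing, it is also unchanged when $v$ varies and $\lambda$ is fixed. Such moves connect $e_{11}$ to $e_{11}+e_{12}$, then to $e_{21}+e_{22}$, and then to $e_{22}$.
\end{proof}

\begin{proposition}\label{prop:null}
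Every universal endomorphism of $W$ is null in the set of all universal endomorphisms of $W$.
\end{proposition}

\begin{proof}
Let $z$ be an additive function on the universal endomorphisms. Given any bijection $X\cong\Omega^3$, let $\alpha_i$ be the universal endomorphism obtained by letting $W$ act on the $i$th factor and trivially on the other two. We claim that
\begin{equation}\label{eq:equal}
z(\alpha_1)=z(\alpha_2).
\end{equation}
Let $p$ be a prime. Identify each factor equivariantly with $\FF_p[\Omega]$, so that $X=\FF_p^3\otimes\FF_p[\Omega]$. For a non-zero idempotent $e\in M_3(\FF_p)$ define
\[
\alpha_e(g)=e\otimes g+(1-e)\otimes1.
\]
This is the action of $W$ on the first factor of the decomposition
\[
X=(\operatorname{im}e\otimes\FF_p[\Omega])\times(\ker e\otimes\FF_p[\Omega]),
\]
so $\alpha_e$ is a universal endomorphism. If $ee'=e'e=0$ then $\alpha_{e+e'}=\alpha_e*\alpha_{e'}$, and moreover $\alpha_{e_{ii}}=\alpha_i$. By Lemma~\ref{lem:idem}, the difference $z(\alpha_1)-z(\alpha_2)$ is killed by $p$. Taking $p=2$ and $p=3$ proves \eqref{eq:equal}.

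Now let $\varphi$ be universal. By Observation~\ref{obs:unique} there is a bijection $X\cong\Omega^4$ such that $\varphi=\beta_1$, where $\beta_i$ denotes the action on the $i$th factor. Since $\Omega\times\Omega\cong\Omega$ under the diagonal action, we can merge any two factors into one and apply \eqref{eq:equal} to the resulting three factors, in any order. Merging the first two gives $z(\beta_1*\beta_2)=z(\beta_3)$. Merging the first and the fourth gives $z(\beta_2)=z(\beta_3)$. Hence $z(\varphi)=z(\beta_1*\beta_2)-z(\beta_2)=0$.
\end{proof}

\section{Highly transitive actions of type $\FP_\infty$}\label{sec:ht}

We now cut $W$ down to a finitely generated subgroup. Because universal endomorphisms are conjugate, a subgroup that is invariant under one of them is invariant under another as soon as it contains one suitable element. Only countably many such elements will be needed, so we can use a theorem of Galvin.

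\begin{theorem}[\cite{Gal95}]\label{thm:galvin}
Every countable subset of $\Sym(X)$ is contained in a subgroup generated by two elements.
\end{theorem}

Fix a universal endomorphism $\varphi$ of $W$ and an injection $f\colon X\to X$ with
\[
f(gx)=\varphi(g)f(x)\quad\text{for all }g\in W,\ x\in X.
\]
The map $f$ is not surjective, since $X_\varphi$ has fixed points and $X$ has none. Write $\FSym(X)$ for the group of finitely supported permutations. For each finite $T\subseteq X$ choose $u_T\in\FSym(X)$ with $u_Tf(x)=x$ for all $x\in T$, and put $\varphi_T(g)=u_T\varphi(g)u_T^{-1}$. For $g\in W_T$ and $x\in T$ we have
\[
\varphi_T(g)x=u_T\varphi(g)f(x)=u_Tf(gx)=x.
\]
So by Lemma~\ref{lem:closure}(2), $\varphi_T$ restricts to a universal endomorphism of $W_T$.

\begin{lemma}\label{lem:U}
Every countable subgroup $A\le W$ lies in a subgroup $U\le W$ such that $\FSym(X)\le U$, $\varphi(U)\le U$, and the following holds for every finite $T\subseteq X$. The group $U_T$ is finitely generated, and $\varphi_T$ restricts to an endomorphism of $U_T$ that is null in some set of endomorphisms of $U_T$.
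\end{lemma}

\begin{proof}
Let $T$ be finite. Proposition~\ref{prop:null} applies to $W_T=\Sym(X\setminus T)$. Together with Observation~\ref{obs:finite}, it shows that $\varphi_T|_{W_T}$ is null in a finite set $\calE_T$ of universal endomorphisms of $W_T$. Each member of $\calE_T$ has the form $g\mapsto w\varphi_T(g)w^{-1}$ with $w\in W_T$. Let $\Sigma_T\subseteq W_T$ be a finite set containing one such $w$ for each member, an infinite cycle with support $X\setminus T$, and a transposition of two consecutive points of that cycle. Then $\FSym(X\setminus T)\le\langle\Sigma_T\rangle$.

By Lemma~\ref{lem:closure}(1) there is $c\in W$ with $\varphi^2(g)=c\varphi(g)c^{-1}$ for all $g\in W$. By Theorem~\ref{thm:galvin}, some finitely generated $U_0\le W$ contains $A$, $c$ and all the sets $\Sigma_T$. Put
\[
U=\langle U_0,\varphi(U_0)\rangle.
\]
This group is finitely generated and contains $\FSym(X)$. It is invariant under $\varphi$, because
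\[
\varphi(U)=\langle\varphi(U_0),c\varphi(U_0)c^{-1}\rangle\le U.
\]

Since $u_T\in U$, the group $U_T=U\cap W_T$ is invariant under $\varphi_T$. As it contains $\Sigma_T$, it is then invariant under every member of $\calE_T$. An additive function on the set of restrictions of these members to $U_T$ pulls back to an additive function on $\calE_T$. So $\varphi_T|_{U_T}$ is null in that set.

Finally $U=\FSym(X)\,U_T$, so $U_T/\FSym(X\setminus T)\cong U/\FSym(X)$ is finitely generated. The group $U_T$ is generated by $\Sigma_T$ together with lifts of generators of this quotient.
\end{proof}

\begin{remark}
The relation $\varphi^2(g)=c\varphi(g)c^{-1}$ makes $U$ finitely generated for the same reason that it makes Thompson's group $F$ finitely generated; compare \cite{FH93}.
\end{remark}

\begin{theorem}\label{thm:ht}
Every countable group embeds in a group that has a highly transitive action of type $\FP_\infty$.
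\end{theorem}

\begin{proof}
Embed the given group $A$ in $W$, for instance through its action on $A\times\N\cong X$. Let $U$ be as in Lemma~\ref{lem:U}, and let
\[
E=\langle U,t\mid tut^{-1}=\varphi(u)\text{ for }u\in U\rangle.
\]
Let $S$ be the direct limit of $X\xrightarrow{f}X\xrightarrow{f}\cdots$, and identify $X$ with the first term. Let $t$ act as the permutation of $S$ induced by $f$ on each term. Then $t|_X=f$, and $S$ is the increasing union of the sets $t^{-m}X$. Let $u\in U$ act by
\[
u(t^{-m}x)=t^{-m}(\varphi^m(u)x)\qquad(m\ge0,\ x\in X).
\]
This is well defined by the equivariance of $f$, and $tut^{-1}$ acts as $\varphi(u)$. So $E$ acts on $S$.

To see that the action is faithful, suppose that an element acts trivially. It has the form $t^{-i}ut^j$ with $i,j\ge0$, and after inverting we may assume $j\ge i$. Its conjugate $ut^{j-i}$ acts trivially too, and maps $X$ onto $uf^{j-i}(X)$. Since $f$ is not surjective we get $j=i$, and then $u=1$.

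Every finite subset of $S$ is moved into $X$ by a power of $t$. As $U$ contains $\FSym(X)$, the action is highly transitive. For the same reason, it remains only to show that $E_T$ is of type $\FP_\infty$ for finite $T\subseteq X$.

The element $s=u_Tt$ fixes $T$ pointwise, and $sus^{-1}=\varphi_T(u)$ for all $u\in U$. Since $U$ and $s$ generate $E$, every element of $E$ has the form $s^{-i}us^j$ with $u\in U$ and $i,j\ge0$. Such an element fixes $T$ pointwise if and only if $u\in U_T$. Hence $E_T$ is a quotient of the ascending HNN extension of $U_T$ along $\varphi_T$, with $s$ as the image of the stable letter. If $s^{-i}us^j=1$ in $E$, then the exponent sum of $t$ shows that $i=j$, and so $u=1$. Thus $E_T$ is isomorphic to this HNN extension, which is of type $\FP_\infty$ by Lemma~\ref{lem:U} and Theorem~\ref{thm:null}.
\end{proof}

\section{Actions with prescribed finiteness properties}\label{sec:transfer}

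Suppose that $H$ is a subgroup of a group $B$ that has an action of type $\FP_\infty$. We build an action whose stabilizers are all extensions with kernel of type $\FP_\infty$ and quotient $H$. The idea is to let $H$ act diagonally on infinitely many copies of the $B$-set. Then its action can be undone on any finite set, but not everywhere. This plays the part that persistence plays in \cite{SWZ19}.

For a group $G$ acting on a set $Y$, write $B\wr_YG=(\bigoplus_YB)\rtimes G$. We use the following special case of results of Bartholdi, de Cornulier and Kochloukova, and of de Cornulier.

\begin{theorem}[\cite{BCK15}, {\cite[Theorem~1.1]{Cor06}}]\label{thm:wreath}
Let the action of $G$ on $Y$ be of type $\F_\infty$, and let $B$ have infinite abelianization. If $B$ is of type $\FP_\infty$ then so is $B\wr_YG$. If $B$ is finitely presented then so is $B\wr_YG$.
\end{theorem}

\begin{proposition}\label{prop:transfer}
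Let $\calP$ be $\FP_\infty$ or $\F_\infty$. Let $B$ have an action of type $\calP$, and let $H\le B$. Then there is a group $P=N\rtimes H$, with $N$ containing a copy of $B$, that has a faithful oligomorphic action with the following property. For every finite set $T$ there is an exact sequence
\[
1\to N_T\to P_T\to H\to1
\]
in which $N_T$ is of type $\calP$.
\end{proposition}

\begin{proof}
Say $B$ acts on $S$, and let $F$ and $Y$ be as in Example~\ref{ex:F}. Replacing $B$ by $B\times F$, acting on $S\sqcup Y$, we may assume that $B$ has infinite abelianization. Then $N=B\wr_YF$ is of type $\calP$ by Theorem~\ref{thm:wreath}. Let $H$ act on $N$ by conjugation in every copy of $B$ and trivially on $F$, and put
\[
P=N\rtimes H=\Bigl(\bigoplus_YB\Bigr)\rtimes(F\times H).
\]
This group acts on $S\times Y$. The copy of $B$ indexed by $y$ acts on $S\times\{y\}$, the group $F$ acts on the second coordinate, and $H$ acts on the first coordinate.

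The action is oligomorphic, already for $N$, because the actions of $B$ and $F$ are. Suppose that $((b_y)_y,g,h)$ acts trivially. Then $g=1$, and $b_yh=1$ for all $y$. Since $b_y=1$ for some $y$, we get $h=1$, and then all $b_y$ are trivial. So the action is faithful.

Let $T\subseteq S\times Y$ be finite. Let $y_1,\dots,y_k$ be the points of its projection to $Y$, and let $T_i\subseteq S$ be its fiber over $y_i$. By the description of stabilizers in Example~\ref{ex:F},
\[
N_T\cong N^{k+1}\times B_{T_1}\times\dots\times B_{T_k},
\]
which is of type $\calP$. Given $h\in H$, let $b\in\bigoplus_YB$ have entry $h^{-1}$ at each $y_i$ and trivial entries elsewhere. Then $bh\in P_T$, so $P_T\to H$ is surjective.
\end{proof}

\section{Proof of the Main Theorem and examples}\label{sec:proof}

The Main Theorem is the case $A=1$ of the following statement. Part (1) of the Corollary is the case $H=1$.

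\begin{theorem}\label{thm:precise}
Let $H$ be a finitely generated group and let $A$ be a countable group. There is a finitely generated simple group $\Gamma$ such that:
\begin{enumerate}
\item $\Gamma$ contains $A$ and $H$, and some quasi-retraction $\Gamma\to H$ is the identity on $H$;
\item for all $n$ and $R$, the group $\Gamma$ is of type $\FP_n(R)$ if and only if $H$ is.
\end{enumerate}
If $H$ is not finitely presented, or if $A\times H$ is finitely generated with solvable word problem, then we can also arrange that:
\begin{enumerate}
\item[(3)] for all $n$, the group $\Gamma$ is of type $\F_n$ if and only if $H$ is.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:ht}, $A\times H$ embeds in a group $B$ that has an action of type $\FP_\infty$. Let $P$ be the group given by Proposition~\ref{prop:transfer}, and let $\Gamma$ be the twisted Brin--Thompson group of its action. The group $P$ is finitely generated, contains $A$, and retracts onto $H$. By Theorem~\ref{thm:BZ}, $\Gamma$ is finitely generated and simple, and the composite $\Gamma\to P\to H$ is a quasi-retraction as required in (1).

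If $H$ is of type $\FP_n(R)$ then so is every $P_T$, and hence so is $\Gamma$ by Proposition~\ref{prop:BZhom}. The converse follows from (1) and Theorem~\ref{thm:alonso}. This proves (2).

If $H$ is not finitely presented, then neither is $\Gamma$ by Theorem~\ref{thm:alonso}. Both groups are then of type $\F_1$ but not $\F_2$, so (3) holds. If $A\times H$ is finitely generated with solvable word problem, we choose $B$ using Theorem~\ref{thm:OAI} instead, so that its action is of type $\F_\infty$. The proofs of (1) and (2) are unchanged. If $H$ is of type $\F_n$ then now so is every $P_T$, and hence so is $\Gamma$ by Theorem~\ref{thm:BZ}. The converse is again Theorem~\ref{thm:alonso}.
\end{proof}

\begin{example}[Linear groups]
Finitely generated linear groups have solvable word problem \cite{Rab60}. So each of them, over any field, is a subgroup and a quasi-retract of a simple group with exactly the same properties $\F_n$ and $\FP_n(R)$. For the field $\mathbb{C}$ this answers \cite[Question~1.10]{LSW25}.
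\end{example}

\begin{example}[Word problem]
Taking $H=1$ and $A$ finitely generated with unsolvable word problem gives a simple group of type $\FP_\infty$ with unsolvable word problem. So Kuznetsov's theorem \cite{Kuz58} has no homological analogue.
\end{example}

We finish with the two counting statements. The first is part (2) of the Corollary.

\begin{corollary}\label{cor:primes}
Let $n\ge2$ be an integer and let $\pi$ be a non-empty proper subset of the primes. There is a simple group of type $\FP_{n-1}$ that is of type $\FP_n(\FF_p)$ if and only if $p\notin\pi$. In particular it is not of type $\FP_n$.
\end{corollary}

\begin{proof}
By the Main Theorem it suffices to find a group with these finiteness properties, simple or not. For $n=2$ this is a theorem of R.~Kropholler \cite[Theorem~6.2]{Kro21}; the group is finitely generated because some prime lies outside $\pi$.

Suppose that $G$ is such a group for $n$. By Theorem~\ref{thm:ht} it embeds in a group $B$ of type $\FP_\infty$. For $G'=B*_GB$, the Bass--Serre tree gives an exact sequence of $RG'$-modules
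\[
0\to R[G'/G]\to R[G'/B]\oplus R[G'/B]\to R\to0
\]
whose middle term is of type $\FP_\infty$. So for $m\ge1$, the group $G'$ is of type $\FP_{m+1}(R)$ if and only if the module $R[G'/G]$ is of type $\FP_m$. This holds if and only if $G$ is of type $\FP_m(R)$. Thus $G'$ is a suitable group for $n+1$.
\end{proof}

Groups of type $\FP_\infty$ are not separated by homological finiteness properties, so for part (3) we use homological Dehn functions instead. Without simplicity the result is due to Kropholler, Leary and Soroko \cite{KLS20}, and homological Dehn functions were studied in this setting in \cite{BKS20}.

\begin{corollary}\label{cor:qi}
There are continuum many quasi-isometry classes of simple groups of type $\FP_\infty$.
\end{corollary}

\begin{proof}
For a finitely generated group $G$, write $\Delta_r(G)$ for the Rips complex whose scale is the ball of radius $r$. The \emph{area} of a null-homologous edge loop in $\Delta_r(G)$ is the least $\ell^1$-norm of an integral $2$-chain that it bounds. Let $\delta_{G,r}(\ell)$ be the largest area of such a loop of length at most $\ell$. This is finite, as there are only finitely many such loops up to translation.

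We first show that there are uncountably many classes. Suppose that $\Gamma_1,\Gamma_2,\dots$ represent all of them. By diagonalization, choose $a\colon\N\to\N$ with
\begin{equation}\label{eq:fast}
\lim_{\ell\to\infty}\frac{a(\ell)}{\delta_{\Gamma_i,r}(C\ell)+\ell}=\infty\quad\text{for all positive integers }i,r,C.
\end{equation}
The Higman--Neumann--Neumann construction \cite[Theorem~IV.3.1 and its proof]{LS77} embeds any group generated by $g_1,g_2,\dots$ in a two-generator group in which $g_\ell$ has length $O(\ell)$. Combining this with Theorem~\ref{thm:ht}, we get a group $B$ of type $\FP_\infty$ and an element $b\in B$ of infinite order such that $b^{a(\ell)}$ is represented by a word $w_\ell$ of length $O(\ell)$. The HNN extension
\[
H=\langle B,s\mid sbs^{-1}=b\rangle
\]
is of type $\FP_\infty$. Let $\gamma_\ell$ be the loop in its Cayley graph that starts at $1$ and reads $sw_\ell s^{-1}w_\ell^{-1}$.

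Define a $1$-cochain $\omega$ on the Cayley graph by giving the edge from $b^j$ to $b^js$ the value $j$, for $j\in\Z$, and all other edges the value $0$. Then $\omega(\gamma_\ell)=-a(\ell)$. The edges from $b^j$ to $b^js$ are exactly those lying over one edge of the Bass--Serre tree, so every loop crosses them equally often in the two directions. It follows that on loops of length at most $L$ we have
\[
|\omega|\le L\cdot\max\{|j| : b^j\text{ has length at most }L\}.
\]
Extend $\omega$ to $\Delta_r(H)$ by summing along a chosen geodesic for each edge. Its values on boundaries of $2$-simplices are then bounded by some constant $C_r$. Hence every $2$-chain in $\Delta_r(H)$ with boundary $\gamma_\ell$ has norm at least $a(\ell)/C_r$.

By the Main Theorem, $H$ is a quasi-retract of a simple group of type $\FP_\infty$, and hence of some $\Gamma_i$. Let $\iota\colon H\to\Gamma_i$ and $\rho\colon\Gamma_i\to H$ be the corresponding maps. Since $\Gamma_i$ is of type $\FP_2$, there are $r$ and $C$ such that every $\iota\gamma_\ell$ is a null-homologous loop of length at most $C\ell$ in $\Delta_r(\Gamma_i)$. Apply $\rho$ to a filling of least norm, and add two triangles per edge to join $\rho\iota\gamma_\ell$ to $\gamma_\ell$. This gives a filling of $\gamma_\ell$ in $\Delta_{r'}(H)$, with $r'$ independent of $\ell$, of norm at most $\delta_{\Gamma_i,r}(C\ell)+2C\ell$. That contradicts \eqref{eq:fast}.

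So for some $k$ there are uncountably many classes with a $k$-generated representative. In the Polish space of marked groups on $k$ generators, the simple groups of type $\FP_\infty$ form a Borel set. Indeed, simplicity and Brown's criterion are expressed by quantifying over integers, words and finite chains. Quasi-isometry is a Borel equivalence relation on this space \cite{Tho08}. By Silver's theorem \cite{Sil80}, a Borel equivalence relation on a standard Borel space that has uncountably many classes has continuum many.
\end{proof}

\begin{remark}
If $H$ is finitely presented with unsolvable word problem, then no finitely presented simple group contains $H$. We do not know whether there is nevertheless always a finitely presented simple group that has the same properties $\FP_n(R)$ as $H$ for all $n$ and $R$. By the Main Theorem, it would be enough to find a finitely presented group with solvable word problem that has them.
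\end{remark}

\end{document}
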